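# Congruences for Whittaker Coefficients of Residual Representations of Brylinski–Deligne Covers

Claude

*Autonomous unpublished manuscript*

## Summary

Let $F$ be a global function field, and let $n$ be a power of a prime $\ell$ that does not divide the class number of $F$. We study the residues of Borel Eisenstein series on the $n$-fold Brylinski–Deligne covers of an arbitrary split simply connected group over $F$.

We prove that the space of theta functions is globally generic as soon as the local theory allows it, and we prove the corresponding statement for degenerate Whittaker coefficients. This includes all exceptional groups. When $\ell$ is prime to the order of the Weyl group, we compute every Whittaker coefficient of the spherical theta function modulo a prime above $\ell$, in terms of the zeta function of $F$.

When $n$ is a prime exceeding the Coxeter number by one, the global constant that local methods leave undetermined is congruent to a power of a Legendre symbol of the class number. For the cubic theta function in characteristic $p\equiv 2 \pmod 3$ we determine this constant exactly.

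## Notations and Terminology

$F$: a function field of genus $g_F$ and class number $h_F$, with constant field $\mathbf F_q$ of characteristic $p$ and adele ring $\mathbb A$. A place $v$ has degree $d_v$, and $q_v=q^{d_v}$. For an idele $a$ we write $|a|=q^{-\deg a}$.

$Z(u)=P(u)/\big((1-u)(1-qu)\big)$: the zeta function of $F$. Thus $P(1)=h_F$ and $P(u)=q^{g_F}u^{2g_F}P(1/qu)$.

$G$: a split, almost simple, simply connected group of rank $r$, with Borel subgroup $B=TU$ and coroot lattice $Y$. We write $\Psi\supset\Psi^+\supset\Delta$ for the roots, positive roots and simple roots, and $\rho,\rho^\vee$ for the half sums of positive roots and coroots. The Weyl group is $W$, with longest element $w_0$, and the Coxeter number is $h_G$. Put $\nu=|\Psi^+|=rh_G/2$, $\operatorname{ht}\alpha=\langle\alpha,\rho^\vee\rangle$ and $K=\prod_vG(O_v)$.

$n=\ell^k$: a prime power dividing $q-1$. We fix an embedding $\mu_n(F)\subset\mathbf C^\times$. **Throughout we assume $\ell\nmid h_F$.**

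$\mathcal O$: the localization of $\mathbf Z[\mu_{np}]$ at a prime $\mathfrak l$ above $\ell$. The sign $\equiv$ denotes congruence modulo $\mathfrak l$ unless another modulus is given. Note that $q\equiv1$, and that $\zeta\equiv 1$ for $\zeta\in\mu_n$.

## 1. Introduction

The poles of an Eisenstein series are read off from its constant term. For Brylinski–Deligne covers, Gao [Gao14] computed this constant term by means of the Gindikin–Karpelevich formula, and used it to describe the residual spectrum of the covers of $\mathrm{SL}_2$ and $\mathrm{GL}_2$. The arithmetic content of these residues lies in their other Fourier coefficients, which govern for example the bias of Gauss sums. Whittaker models are not unique on covers, so these coefficients are residues of Dirichlet series with no Euler product.

### 1.1 Theta representations and their Whittaker coefficients

Two basic questions remain after the local theory has been exhausted.

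The first is whether the Whittaker coefficients vanish identically. Kazhdan and Patterson [KP84] settled this for $\mathrm{GL}_r$, and Cai [Cai] treated the degenerate coefficients there. These results rest on the Fourier expansion along the mirabolic subgroup. For a general group the local question is studied in [Gao17], but local genericity does not formally imply global genericity. Friedberg and Ginzburg [FG] point out that a global result was lacking already for the sevenfold cover of $\mathrm{Sp}_6$.

The second is the value of the coefficients. Even when the local models are unique, they determine the coefficients only up to a global constant. As Patterson remarks in [Pat], this ambiguity is present for triple covers. Over a rational function field one can compute explicitly (cf. [Hof92], [Pat], [Fri], [Che]). We allow arbitrary genus.

### 1.2 Main results

Let $\overline G(\mathbb A)$ be the $n$-fold cover attached to a Weyl-invariant quadratic form $Q$ on $Y$, and put $n_\alpha=n/\gcd(n,Q(\alpha^\vee))$. Let $\Theta$ be the space of residual theta functions (§2.1).

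**Theorem A.** *Let $J\subseteq\Delta$, and suppose that $\operatorname{ht}\alpha<n_\alpha$ for every positive root $\alpha$ in the span of $J$. Then some function in $\Theta$ has a nonzero Fourier coefficient along $U$, for a character which is nontrivial on exactly the simple root groups indexed by $J$. In particular, if $\operatorname{ht}\alpha<n_\alpha$ for all $\alpha\in\Psi^+$, then $\Theta$ is globally generic.*

The last condition is the one imposed by the local theory (Remark 3.2). For $E_8$ with $Q(\alpha^\vee)=1$ it reads $n\ge30$.

For the next two theorems assume that $\ell$ divides neither $|W|$ nor any $Q(\alpha^\vee)$. Let $\theta\in\Theta$ be the spherical theta function whose constant term at the identity is $1$.

A family $\omega=(\omega_\alpha)_{\alpha\in\Delta}$ of nonzero differentials of $F$ defines a generic character of $U$, and so a Whittaker coefficient $\mathcal W_\omega(\theta,t)$ for $t\in\overline T(\mathbb A)$. Define coweights $\lambda_v$ by $\langle\alpha,\lambda_v\rangle=\operatorname{ord}_v(\alpha(t)\omega_\alpha)$ for $\alpha\in\Delta$. The coefficient vanishes unless all $\lambda_v$ are dominant, which we assume.

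Let $V_\lambda$ be the irreducible representation of the dual Lie algebra with highest weight $\lambda$. Put $\chi_\lambda^{(d)}=\sum_\mu\dim V_\lambda(\mu)\,e^{d\mu}$. Let $\langle\,\cdot\,\rangle_0$ denote the coefficient of the identity in the group ring $\mathbf F_\ell[Y/nY]$.

**Theorem B.** *The coefficient $\mathcal W_\omega(\theta,t)$ lies in $\mathcal O$, and*
$$\mathcal W_\omega(\theta,t)\equiv\frac1{|W|}\Big\langle\prod_{\alpha>0}\frac{e^{(g_F-1)\alpha^\vee}(1-e^{\alpha^\vee})^2}{P(e^{\alpha^\vee})}\ \prod_v\chi_{\lambda_v}^{(d_v)}\Big\rangle_0. \tag{1.1}$$
*If $n=\ell=h_G+1$, this becomes*
$$\mathcal W_\omega(\theta,t)\equiv\Big(\frac{-h_F}{\ell}\Big)^{r}\ \prod_v\dim V_{\lambda_v}. \tag{1.2}$$

The number $h_G+1$ is prime for each of $G_2,F_4,E_6,E_7,E_8$, so (1.2) applies to all of them. In odd rank it shows that the global constant depends on the class number modulo $\ell$.

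**Theorem C.** *Assume also $n\ge h_G$. Let $\phi\neq0$ be a Hecke eigenform which is a linear combination of iterated residues of the spherical Borel Eisenstein series, at a point where all the root values of the Satake parameter lie in $q^{\mathbf Z}$. Then $\phi$ is globally generic.*

**Theorem D.** *Let $G=\mathrm{SL}_2$, $n=3$, $Q(\alpha^\vee)=1$ and $p\equiv2\pmod 3$. Then $q$ is a square, and we let $\sqrt q$ be its square root congruent to $1$ modulo $3$. If the divisor of $\alpha(t)\omega$ is $3D'$ with $D'$ effective, then*
$$\mathcal W_\omega(\theta,t)=\zeta\,\Big(\frac{-h_F}{3}\Big)\sqrt q^{\,g_F-1}\,q^{-\deg D'},\qquad \zeta^3=1 .$$

The factor $\zeta$ cannot be avoided, since it changes with the choice of $t$ in the cover.

The method is reduction modulo $\mathfrak l$, under which genuine functions become functions on the linear group. The Casselman–Shalika formula then computes the reduction of the Whittaker coefficient of an Eisenstein series. A congruence of power series says nothing about residues until the denominator has been removed exactly. We find that denominator from the Gindikin–Karpelevich formula and from the vanishing of the Eisenstein series on certain walls.

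Reduction modulo $1-\zeta$ is a classical device for character sums. Prime power orders also play a special role in Ma's work on Patterson's conjecture over $\mathbf F_q[t]$ [Ma]. Formula (1.1) has the shape of the Verlinde formula, and (1.2) resembles Murakami's congruence for quantum invariants of rational homology spheres [Mur95].

Our results do not reach number fields, degrees that are not prime powers, or the case $\ell\mid h_F$. See Section 6.

## 2. The covering group and its Eisenstein series

### 2.1 Basic set-up

The cover $\overline G(\mathbb A)$ splits over $G(F)$, $U(\mathbb A)$ and $K$, compatibly on unipotent elements (cf. [BD01, §§10–11]). We regard these three groups as subgroups. The standard elements $\overline w_\alpha$ and $\overline h_\alpha(a)$ are products of unipotent elements. Hence $\overline h_\alpha(a)$ lies in $G(F)$ for $a\in F^\times$, and in $K$ for a unit idele $a$. We represent $W$ by elements of $G(\mathbf F_q)$.

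The vectors $n_\alpha\alpha^\vee$ form a root system with Weyl group $W$. Let $\Lambda\subseteq Y$ be the lattice they span; it has basis $\{n_\alpha\alpha^\vee\}_{\alpha\in\Delta}$. We use the following facts from [Gao14, §§2.1, 3.2, 4.3], whose proofs do not depend on the characteristic. With $(\,,)$ the $n$-th Hilbert symbol,
$$\overline h_\alpha(a)\overline h_\alpha(b)=(a,b)^{Q(\alpha^\vee)}\overline h_\alpha(ab),\qquad [\overline h_\alpha(a),\overline h_\beta(b)]=(a,b)^{Q(\alpha^\vee)\langle\alpha,\beta^\vee\rangle}, \tag{2.1}$$
$$\overline w_\alpha^{-1}e_\alpha(u)=\overline h_\alpha(u^{-1})\,e_\alpha(-u)\,e_{-\alpha}(-u^{-1})\qquad(u\in F_v^\times). \tag{2.2}$$
Moreover $n_\alpha\alpha^\vee\otimes a\mapsto\overline h_\alpha(a^{n_\alpha})$ defines a $W$-equivariant homomorphism $s$ from $\Lambda\otimes\mathbb A^\times$ to the center of $\overline T(\mathbb A)$. Denote its image by $\mathcal Z$.

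Define $H:\overline G(\mathbb A)\to Y$ through the Iwasawa decomposition, with $H(y(a))=(\deg a)\,y$ on the torus. Let $\mathcal T=\operatorname{Hom}(\Lambda,\mathbf C^\times)$. For $x\in\mathcal T$ write $x^\lambda=x(\lambda)$ and $x_\alpha=x^{n_\alpha\alpha^\vee}$.

For $y\in Y$, a *$y$-section* is a smooth genuine function $\varphi$ on $\overline G(\mathbb A)$ which is left invariant under $U(\mathbb A)T(F)\mathcal Z$ and supported in $H^{-1}(y+\Lambda)$. Put
$$\varphi_x(g)=\varphi(g)\,q^{-\langle\rho,H(g)\rangle}x^{H(g)-y},\qquad E(g,\varphi_x)=\sum_{\gamma\in B(F)\backslash G(F)}\varphi_x(\gamma g).$$
The functions $\varphi_x$ span a sum $I(x)$ of principal series representations.

We use the general theory of [MW95, II.1 and IV.1], which covers both covering groups and function fields. The series converges when the $|x_\alpha|$, $\alpha\in\Delta$, are small, and it is rational in $x$. Its constant term is $\sum_wM(w,x)\varphi_x$, and its singularities are those of its constant term. It satisfies $E(\varphi_x)=E(M(w,x)\varphi_x)$.

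Let $x^0$ be the point with $x^0_\alpha=q^{-1}$ for all $\alpha\in\Delta$. The space $\Theta$ is spanned by the values at $x^0$ of the functions $\prod_{\alpha\in\Delta}(1-qx_\alpha)\,E(\varphi_x)$. It is the sum of the residual theta representations attached to the exceptional characters.

### 2.2 Sections with values in roots of unity

The degrees of the places have greatest common divisor $1$, so we can fix a place $\infty$ whose degree $d$ is prime to $\ell$. Put $K^\infty=\prod_{v\ne\infty}G(O_v)$, and let $\mathcal U$ be the group of unit ideles congruent to $1$ at $\infty$.

**Lemma 2.1.** (i) *There is a unique $K$-invariant $0$-section $\varphi^{\rm sph}$ with $\varphi^{\rm sph}(1)=1$. Its values on $H^{-1}(\Lambda)$ lie in $\mu_n$.*

(ii) *For each $y\in Y$ there is a genuine function $\tau_y$ on $\overline T(\mathbb A)$, left invariant under $T(F)\mathcal Z$ and right invariant under $Y\otimes\mathcal U$, which takes values in $\mu_n$ on $H^{-1}(y+\Lambda)$ and vanishes elsewhere.*

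*Proof.* Let $m\mid n$. Multiplication by $m$ is bijective on the degree zero class group. The map $\mathbf F_q^\times/m\to\mathbf F_{q^d}^\times/m$ is also bijective, since its composite with the norm is the $d$-th power. Two facts follow.

(a) An idele of degree divisible by $m$ lies in $F^\times\mathbb A^{\times m}\,\mathcal U$.

(b) Suppose $\gamma a^mu=1$ with $\gamma\in F^\times$ and $u$ a unit idele. Then $\gamma=\kappa b^m$ with $\kappa\in\mathbf F_q^\times$ and $b\in F^\times$. If $u\in\mathcal U$, one may take $\kappa=1$.

We apply these to the coordinate of each simple coroot $\alpha^\vee$, with $m=n_\alpha$.

Choose $t_y\in\overline T(\mathbb A)$ with $H(t_y)=y$. By (a), each element of $\overline T(\mathbb A)\cap H^{-1}(y+\Lambda)$ has the form $\zeta\gamma s(a)t_yu$ with $\zeta\in\mu_n$, $\gamma\in T(F)$ and $u\in Y\otimes\mathcal U$. Let $\tau_y$ take the value $\zeta$ there.

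To see that this is well defined, suppose $\gamma s(a)t_yu=\zeta t_y$. By (b), $\gamma=s(b)$ in $G(F)$ for some $b\in\Lambda\otimes F^\times$. Then $ab$ has unit coordinates and $u=s(ab)^{-1}$ in $K$. These elements are central, so $\zeta=1$. This proves (ii).

For (i), take $t_0=1$ and let $u$ range over $T(\mathbb A)\cap K$. Now $\gamma=\kappa s(b)$ with $\kappa\in T(\mathbf F_q)\subset K$. Hence $\zeta=\kappa s(ab)u\in K$, and so $\zeta=1$. Extend the resulting function to $\overline G(\mathbb A)$ by the Iwasawa decomposition. ∎

For an open subgroup $U_\infty\subseteq U(O_\infty)$, define a $K^\infty$-invariant $y$-section by
$$\varphi^y(u\,t\,k\,w_{0,\infty}\,u')=\tau_y(t)\qquad(u\in U(\mathbb A),\ k\in K^\infty,\ u'\in U_\infty),$$
and $\varphi^y=0$ elsewhere. Here $w_{0,\infty}$ is $w_0$ placed at $\infty$.

We treat two cases in parallel, and attach to each a polynomial $A$ and a function $\varphi^{\rm lin}$ on $G(\mathbb A)$.

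- For $K$-invariant sections, $A(u)=P(u)$. For $\varphi=\varphi^{\rm sph}$ we put $y=0$ and $\varphi^{\rm lin}=1$.
- For $K^\infty$-invariant sections, $A(u)=P(u)(1+u+\dots+u^{d-1})$. For $\varphi=\varphi^y$ we let $\varphi^{\rm lin}$ be the characteristic function of the set of $g$ with $g_\infty\in B(F_\infty)w_0U_\infty$.

In both cases $A\in\mathbf Z[u]$, $A(0)=1$ and $\ell\nmid A(1)$. By Lemma 2.1,
$$\varphi(g)\equiv\mathbf 1_{y+\Lambda}(H(g))\cdot\varphi^{\rm lin}(g). \tag{2.3}$$

### 2.3 Intertwining operators and the normalized Eisenstein series

Put
$$c(u)=q^{1-g_F}\frac{Z(u)}{Z(u/q)}=q^{1-g_F}\frac{P(u)(1-u/q)}{(1-qu)P(u/q)} .$$
Since $P(1/q)=q^{-g_F}P(1)$, we have $c(1)=-1$.

**Lemma 2.2.** *In each of the two cases, the operator $\prod_{\alpha>0,\,w\alpha<0}(1-qx_\alpha)A(x_\alpha/q)\cdot M(w,x)$ is holomorphic on $\mathcal T$. Moreover*
$$M(w,x)\varphi_x^{\rm sph}=\prod_{\alpha>0,\,w\alpha<0}c(x_\alpha)\cdot\varphi^{\rm sph}_{wx}. \tag{2.4}$$

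*Proof.* By the cocycle relation we may take $w=s_\alpha$ with $\alpha$ simple. At a place $v$ where the section is spherical, the Gindikin–Karpelevich formula [Gao14, §4.3] contributes the factor $(1-(x_\alpha/q)^{d_v})/(1-x_\alpha^{d_v})$. Normalizing the measure so that $F\backslash\mathbb A$ has volume one contributes $q^{1-g_F}$. This proves the first case. It also gives (2.4), because the restriction of $\varphi^{\rm sph}$ to the torus is $W$-invariant by construction.

In the second case the product over $v\ne\infty$ equals
$$\frac{P(x_\alpha)(1-x_\alpha^d)}{(1-qx_\alpha)A(x_\alpha/q)} .$$
At $\infty$, the last factor of (2.2) acts trivially when $|u|$ is large. So the tail of the local integral is a geometric series with ratio $x_\alpha^d$, and its poles are cancelled by $1-x_\alpha^d$. ∎

**Lemma 2.3.** *Let $\alpha\in\Delta$ and $x_\alpha=1$, so that $s_\alpha x=x$. Then $M(s_\alpha,x)f=-f$ for every $K^\infty$-invariant $f\in I(x)$.*

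*Proof.* Fix $g$. Choose a finite set $S\ni\infty$ of places such that $g$ is integral outside $S$ and $O_S$ is a principal ideal domain. Put $f$ in a holomorphic family $f_x$. Then
$$M(s_\alpha,x)f_x(g)=c(x_\alpha)\prod_{v\in S}\frac{1-x_\alpha^{d_v}}{1-(x_\alpha/q)^{d_v}}\int_{F_S}f_x(\overline w_\alpha^{-1}e_\alpha(u)g)\,du .$$
The product vanishes to order $|S|$ at $x_\alpha=1$, and each variable $u_v$ produces at most a simple pole. So in the limit only the region where all the $u_v$ are large contributes. There, by (2.2), the integrand is $f_x(\overline h_\alpha(u^{-1})g)$.

When $x_\alpha=1$, the function $\Phi(a)=|a|^{-1}f(\overline h_\alpha(a)g)$ descends to the finite group $V=F_S^\times/F_S^{\times n_\alpha}$. At a place $v$, one period consists of $n_\alpha$ valuations, each of measure $1-q_v^{-1}$ for $du/|u|$. Summing the geometric series gives
$$M(s_\alpha,x)f(g)=c(1)\,n_\alpha^{|S|}\cdot\frac1{|V|}\sum_{a\in V}\Phi(a).$$

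For $\gamma\in O_S^\times$, left invariance under $\overline h_\alpha(\gamma)$ and (2.1) give $\Phi(a)=(\gamma,a)^{Q(\alpha^\vee)}\Phi(\gamma a)$. The pairing $(\,,)^{Q(\alpha^\vee)}$ is perfect on $V$, which has order $n_\alpha^{2|S|}$. By class field theory, the image $L$ of $O_S^\times$ in $V$ is its own annihilator.

Averaging over $\gamma$ therefore restricts the sum to $a\in L$, where $\Phi(a)=\Phi(1)=f(g)$. Since $|L|=n_\alpha^{|S|}$, the result is $c(1)f(g)=-f(g)$. ∎

**Proposition 2.4.** *In each of the two cases put*
$$D(x)=\prod_{\alpha>0}D_1(x_\alpha),\qquad D_1(u)=\frac{(1-qu)A(u/q)}{1-u}.$$
*Then $D(x)E(g,\varphi_x)$ is a Laurent polynomial in $x$ for every $g$. Its value at $x^0$ belongs to $\Theta$.*

*Proof.* By Lemma 2.2, $\prod_{\alpha>0}(1-qx_\alpha)A(x_\alpha/q)\cdot E(\varphi_x)$ has holomorphic constant term, so it is holomorphic. In particular the Eisenstein series and the intertwining operators are regular at a general point of each divisor $x_\alpha=1$.

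If $\alpha$ is simple, the functional equation and Lemma 2.3 give $E(f)=-E(f)$ at such a point, for every $K^\infty$-invariant $f$. If $\alpha$ is any positive root, choose $w$ with $w\alpha\in\Delta$. Then $E(\varphi_x)=E(M(w,x)\varphi_x)=0$ at a general point of $x_\alpha=1$.

These divisors are reduced and distinct, so we may divide by $\prod_{\alpha>0}(1-x_\alpha)$. A rational function which is holomorphic on $\mathcal T$ is a Laurent polynomial.

Finally, the factors of $D$ other than $1-qx_\alpha$, $\alpha\in\Delta$, are finite and nonzero at $x^0$. ∎

The division by $\prod_{\alpha>0}(1-x_\alpha)$ is essential. Without it, the congruences below would all read $0\equiv0$.

## 3. The congruence and the genericity of theta representations

### 3.1 Reduction modulo $\mathfrak l$

A differential $\eta$ of $F$ defines the character $a\mapsto\exp\big(2\pi i\operatorname{Tr}_{\mathbf F_q/\mathbf F_p}\operatorname{Res}(a\eta)/p\big)$ of $F\backslash\mathbb A$. A family $\omega=(\omega_\alpha)_{\alpha\in\Delta}$ of differentials, some of which may be zero, thus defines a character $\psi_\omega$ of $U(F)\backslash U(\mathbb A)$. Put
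$$\mathcal W_\omega(\phi,g)=\int_{U(F)\backslash U(\mathbb A)}\phi(ug)\overline{\psi_\omega(u)}\,du .$$

We consider either $\varphi=\varphi^{\rm sph}$ with all $\omega_\alpha\ne0$, or $\varphi=\varphi^y$ with $g=1$ and $\omega$ arbitrary. In both situations only the open Bruhat cell contributes. In the first this is because $\psi_\omega$ is generic, and in the second it is because of the support at $\infty$. Hence
$$\mathcal W_\omega(E(\varphi_x),g)=\int_{U(\mathbb A)}\varphi_x(w_0ug)\overline{\psi_\omega(u)}\,du. \tag{3.1}$$

The sets $\{u:H(w_0ug)=\mu\}$ are compact and open. They are empty unless $\mu$ lies in a fixed translate of the cone spanned by the simple coroots. So the Jacquet integral of the linear group defines a formal series with coefficients in $\mathcal O$:
$$\mathcal L=\sum_{\mu\in Y}e^\mu\,q^{-\langle\rho,\mu\rangle}\int_{H(w_0ug)=\mu}\varphi^{\rm lin}(w_0ug)\overline{\psi_\omega(u)}\,du .$$

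For a series $\sum a_\mu e^\mu$ with only finitely many nonzero terms in the coset $y+\Lambda$, write $\langle\sum a_\mu e^\mu\rangle_y=\sum_{\mu\in y+\Lambda}a_\mu$.

**Proposition 3.1.** *Suppose that $x_\alpha\in q^{\mathbf Z}$ for all $\alpha$. Then the value at $x$ of the Laurent polynomial $N(x)=D(x)\mathcal W_\omega(E(\varphi_x),g)$ lies in $\mathcal O$, and*
$$N(x)\equiv\Big\langle\mathcal L\cdot\prod_{\alpha>0}A(e^{\alpha^\vee})^{n_\alpha}\bmod\mathfrak l\Big\rangle_y .$$

*Proof.* Write $e^\lambda$ for the monomial $x^\lambda$, and expand (3.1) according to the value of $H$. The resulting series has coefficients in $\mathcal O$. By (2.3) it is congruent to $e^{-y}$ times the part of $\mathcal L$ supported on $y+\Lambda$.

The series $D_1(u)$ lies in $\mathcal O[[u]]$, and it is congruent to $A(u)$ because $q\equiv1$. As $n_\alpha$ is a power of $\ell$,
$$D\equiv\prod_{\alpha>0}A(e^{n_\alpha\alpha^\vee})\equiv\prod_{\alpha>0}A(e^{\alpha^\vee})^{n_\alpha}.$$
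This series is supported on $\Lambda$, so multiplying by it commutes with restricting to the coset $y+\Lambda$.

Therefore $N$ has coefficients in $\mathcal O$, and $e^yN$ is congruent to the part of $\mathcal L\prod A(e^{\alpha^\vee})^{n_\alpha}$ supported on $y+\Lambda$. By Proposition 2.4, $N$ has finitely many terms. Each monomial $x^\lambda$ is congruent to $1$, so $N(x)$ is congruent to the sum of the coefficients of $N$. ∎

The bracket of a Laurent polynomial over $\mathbf F_\ell$ depends only on its image in
$$\mathcal A=\mathbf F_\ell[Y/\Lambda].$$
Since $Y/\Lambda$ is a finite $\ell$-group, the augmentation ideal of $\mathcal A$ is nilpotent. Thus an element with nonzero augmentation is a unit.

### 3.2 Proof of Theorem A

The ring of functions regular away from $\infty$ has class number $dh_F$, which is prime to $\ell$. So each of its ideal classes contains the $\ell$-th power of an integral ideal. Hence there is a differential $\eta\neq0$ such that $m_v=\operatorname{ord}_v\eta$ is a nonnegative multiple of $\ell$ for every $v\ne\infty$.

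Take $\omega_\alpha=\eta$ for $\alpha\in J$, and $\omega_\alpha=0$ otherwise. Choose $U_\infty$ so small that $\psi_\omega$ is trivial on it. Let $\Psi'$ be the set of positive roots in the span of $-w_0J$, and let $W'$ be the corresponding Weyl group. The hypothesis $\operatorname{ht}\alpha<n_\alpha$ holds on $\Psi'$.

The series $\mathcal L$ does not depend on $y$, and it is an Euler product. Its factor at $\infty$ is the volume of $U_\infty$. At $v\ne\infty$, apply the Gindikin–Karpelevich formula to the unipotent radical of the parabolic subgroup attached to $J$, and the Casselman–Shalika formula [CS80] to its Levi factor. The result is
$$S_v\cdot\prod_{\alpha\in\Psi'}(1-q_v^{-1}e^{d_v\alpha^\vee})\prod_{\alpha\in\Psi^+\setminus\Psi'}\frac{1-q_v^{-1}e^{d_v\alpha^\vee}}{1-e^{d_v\alpha^\vee}},$$
where
$$S_v=\prod_{\alpha\in\Psi'}\big(1+e^{d_v\alpha^\vee}+\dots+e^{m_vd_v\alpha^\vee}\big).$$

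The product over $\Psi^+\setminus\Psi'$ is congruent to $1$. Also $\prod_{v\ne\infty}(1-(u/q)^{d_v})=(1-u)/A(u/q)$. Thus, for some integer $j$,
$$\mathcal L\equiv p^j\prod_{v\ne\infty}S_v\prod_{\alpha\in\Psi'}\frac{1-e^{\alpha^\vee}}{A(e^{\alpha^\vee})}.$$

After multiplication by $\prod_{\alpha>0} A(e^{\alpha^\vee})^{n_\alpha}$ this becomes a polynomial. The augmentations of $S_v$ and $A(e^{\alpha^\vee})$ are $(m_v+1)^{|\Psi'|}$ and $A(1)$, both prime to $\ell$. So Proposition 3.1 gives, for the section $\varphi^y$,
$$N(x^0)\equiv\langle\epsilon\,\delta'\rangle_y,\qquad\delta'=\prod_{\alpha\in\Psi'}(1-e^{\alpha^\vee})=\sum_{w\in W'}\operatorname{sgn}(w)\,e^{\rho^\vee-w\rho^\vee},$$
where $\epsilon$ is a unit of $\mathcal A$ independent of $y$.

We claim that $\delta'\ne0$ in $\mathcal A$. Suppose that $\rho^\vee-w\rho^\vee\in\Lambda$ for some $w\in W'$. This vector then lies in the lattice $\Lambda'$ spanned by the $n_\alpha\alpha^\vee$ with $\alpha\in\Psi'$. The group $W'\ltimes\Lambda'$ is the affine Weyl group whose walls are $\langle\alpha,\cdot\rangle\in n_\alpha\mathbf Z$ for $\alpha\in\Psi'$. Since $0<\operatorname{ht}\alpha<n_\alpha$, the point $\rho^\vee$ lies on no wall, so its stabilizer is trivial and $w=1$. Hence $\langle\delta'\rangle_0=1$, which proves the claim.

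It follows that $\epsilon\delta'\ne0$, so $N(x^0)\ne0$ for some $y$. By Proposition 2.4, $N(x^0)$ is a $\psi_\omega$-coefficient of a function in $\Theta$. ∎

**Remark 3.2.** By [Gao17, Theorem 1.1], which is stated for $p$-adic fields, an unramified theta representation has no Whittaker functional for an unramified additive character unless some point of $\rho^\vee+Y$ has trivial stabilizer in $W\ltimes\Lambda$. Moving such a point into the fundamental alcove gives a strictly dominant coweight, and so $\rho^\vee$ lies in that alcove as well. This local condition is therefore exactly $\operatorname{ht}\alpha<n_\alpha$ for all $\alpha>0$.

## 4. The spherical residual spectrum

In this section $\ell$ divides neither $|W|$ nor any $Q(\alpha^\vee)$. So $\ell$ is odd, $\Lambda=nY$, and $\rho^\vee$ has a well-defined class in $Y/nY$. We take $\varphi=\varphi^{\rm sph}$ and $A=P$.

### 4.1 Proof of Theorem B

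For $g=t$, the Casselman–Shalika formula gives, up to a power of $q$,
$$\mathcal L=e^{w_0H(t)}\prod_{\alpha>0}Z(e^{\alpha^\vee}/q)^{-1}\prod_ve^{-d_vw_0\lambda_v}\chi_{\lambda_v}^{(d_v)} .$$
We have $\sum_vd_v\lambda_v=H(t)+(2g_F-2)\rho^\vee$, so the monomials multiply to $\prod_{\alpha>0}e^{(g_F-1)\alpha^\vee}$. Next, $Z(u/q)^{-1}\equiv(1-u)^2/P(u)$, and $P(e^{\alpha^\vee})^n=h_F$ in $\mathcal A$.

Write $\Xi$ for the element of $\mathcal A$ inside the bracket in (1.1). Proposition 3.1 gives
$$D(x)\,\mathcal W_\omega(E(\varphi_x^{\rm sph}),t)\equiv h_F^\nu\,\langle\Xi\rangle_0\qquad\text{whenever all }x_\alpha\in q^{\mathbf Z}. \tag{4.1}$$

We now compute the constant term of $D(x)E(\varphi^{\rm sph}_x)$ at $x=x^0$ and $g=1$, using (2.4). If $w\ne w_0$, some simple root $\alpha$ has $w\alpha>0$, and the factor $D_1(x_\alpha)$ kills the term of $w$. The remaining term is
$$C=\prod_{\alpha>0}q^{1-g_F}P(x^0_\alpha)\cdot\prod_{\alpha>0}\frac{1-x^0_\alpha/q}{1-x^0_\alpha}.$$
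The second product equals $\sum_{w\in W}q^{-\operatorname{length}(w)}$ by [Mac72]. Hence $C\equiv h_F^\nu|W|$, which is a unit. By definition $\theta$ is the value of $C^{-1}D(x)E(\varphi_x^{\rm sph})$ at $x^0$. Dividing (4.1) by $C$ proves (1.1).

To obtain (1.2), put $a=\sum_w\operatorname{sgn}(w)e^{w\rho^\vee}$ and $\bar a=\sum_w\operatorname{sgn}(w)e^{-w\rho^\vee}$. The Weyl denominator formula gives
$$\Xi=(-1)^\nu a\bar a\,f,\qquad f=\prod_v\chi^{(d_v)}_{\lambda_v}\Big/\prod_{\alpha>0}e^{-g_F\alpha^\vee}P(e^{\alpha^\vee}). \tag{4.2}$$
The element $f$ is $W$-invariant, because $u^{-g_F}P(u)$ is invariant modulo $\ell$ under $u\mapsto u^{-1}$. If $n\ge h_G$, the classes $w\rho^\vee$ are distinct, as in §3.2. Hence
$$\langle a\bar a\rangle_0=|W|. \tag{4.3}$$

Now let $n=\ell=h_G+1$. Stabilizers of points of $Y/\ell Y$ are generated by reflections, so an anti-invariant element of $\mathcal A$ is supported on the free orbits. These orbits correspond to the points of $Y$ in the open fundamental alcove of $W\ltimes\ell Y$.

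The coweights in that alcove are the $\rho^\vee+\mu$ with $\mu$ zero or minuscule. They are pairwise incongruent modulo $Y$, so there is only one free orbit. Thus $fa$ is a scalar multiple of $a$. Since the augmentation ideal is nilpotent, the scalar is the augmentation of $f$, namely $h_F^{-\nu}\prod_v\dim V_{\lambda_v}$.

By (4.2) and (4.3),
$$\mathcal W_\omega(\theta,t)\equiv(-h_F)^{-\nu}\prod_v\dim V_{\lambda_v}.$$
Finally $\nu=r(\ell-1)/2$, and Euler's criterion gives (1.2). ∎

**Example 4.1.** Let $G=\mathrm{SL}_2$ and $F=\mathbf F_q(T)$, and let the divisor of $\alpha(t)\omega$ be a single place of degree $2j$. The right side of (1.1) is $\frac12\langle(u-2+u^{-1})(u^j+u^{-j})\rangle_0$, computed in $\mathbf F_\ell[u]/(u^n-1)$. This is $-2$ if $n\mid j$, and $1$ if $j\equiv\pm1\pmod n$. So the theta coefficient is nonzero at every place of these degrees.

### 4.2 Proof of Theorem C

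Put $\mathcal E(x)=\prod_{\alpha>0}x_\alpha^{-g_F}\cdot D(x)E(\varphi^{\rm sph}_x)$. The functional equation of $P$ gives $D_1(u)c(u)=u^{2g_F}D_1(u^{-1})$. By (2.4), $\mathcal E$ is therefore $W$-invariant. Fix a point $x$ with all $x_\alpha\in q^{\mathbf Z}$.

We first show that $\mathcal E(x)$ is generic. Take all $\omega_\alpha$ equal to a differential $\eta$ with $\operatorname{ord}_\infty\eta=0$. As $n$ is odd, there is an idele $b$ with $b_\infty=1$ such that the divisor of $b^2\eta$ is $n$ times an effective divisor. Let $t$ lie above $(2\rho^\vee)(b)\,\mu(\varpi_\infty)$, where $\mu\in Y$ is dominant and $\varpi_\infty$ is a uniformizer.

Then in (4.2) we have $f=f_0\chi_\mu^{(d)}$, with $f_0$ independent of $\mu$. The element $f_0$ is an invariant unit, since $\dim V_{nm\rho^\vee}=(nm+1)^\nu$. The $\chi_\mu^{(d)}$ span $\mathcal A^W$, because $\ell\nmid d|W|$. So $f_0^{-1}$ is a linear combination of them, and (4.3) shows that $\langle\Xi\rangle_0\ne0$ for some $\mu$. By (4.1), $\mathcal E(x)$ is generic. In particular it is nonzero.

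It remains to show that $\phi$ is a multiple of $\mathcal E(x)$. Let $R$ be the local ring of $\mathcal T/W$ at the image of $x$. Let $M$ be the $R$-module of linear forms on $R$ that vanish on a power of the maximal ideal. An iterated residue is a linear combination of Taylor coefficients of $\mathcal E$, so $\phi=\partial\mathcal E$ for some $\partial\in M$.

Under our hypotheses the bilinear form of $Q$ is nondegenerate modulo $\ell$. By the Satake isomorphism [Gao14, §4.1], the spherical Hecke operators at $\infty$ therefore multiply $\mathcal E(z)$ by the functions $S(z^d)$, with $S\in\mathbf C[\mathcal T]^W$ arbitrary. The points $x$ and $x^d$ are real and positive, so they have the same stabilizer in $W$. Hence these functions are dense in $R$.

It follows that the kernel of the map $\partial\mapsto\partial\mathcal E$ is an $R$-submodule of $M$. Every nonzero submodule of $M$ contains evaluation at $x$, and $\mathcal E(x)\ne0$, so this map is injective. Since $\phi$ is an eigenform, the line spanned by $\partial$ is then a submodule. Therefore $\partial$ is a multiple of evaluation at $x$. ∎

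## 5. The constant of the cubic theta function

We now prove Theorem D, and keep its hypotheses.

The function $\theta$ is the restriction to $\mathrm{SL}_2$ of the spherical theta function on a cubic cover of $\mathrm{GL}_2$ whose local theta representations have unique Whittaker models. We use the resulting factorization [KP84, §§I.3–I.4, II.2]. It says that there is a constant $c_F$ such that, whenever the divisor $\mathfrak D$ of $\alpha(t)\omega$ is effective,
$$\mathcal W_\omega(\theta,t)=(\text{root of unity})\cdot c_F\prod_vb_v(\operatorname{ord}_v\mathfrak D). \tag{5.1}$$
Here
$$b_v(3j)=q_v^{-j},\qquad b_v(3j+1)=q_v^{-j-1}\mathbf g_v,\qquad b_v(3j+2)=0,$$
and $\mathbf g_v$ is a cubic Gauss sum of the residue field at $v$.

The next lemma is the Rankin–Selberg argument of Kazhdan and Patterson. We carry it out in our normalization.

**Lemma 5.1.** $|c_F|^2=q^{g_F-1}$.

*Proof.* We first show that $|\theta|^2$ has mean value $1$. Consider the pseudo-Eisenstein series
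$$\Phi=\frac1{2\pi i}\oint E(\varphi_x^{\rm sph})\frac{dx}x,$$
taken over a small circle. It is attached to the restriction of $\varphi^{\rm sph}$ to $H^{-1}(0)$.

Moving the contour to $|x|=1$ shows that the residual component of $\Phi$ is $\kappa\theta$, where $\kappa=-\operatorname{Res}_{x=1/q}c(x)/x$. Unfolding shows that $\kappa\|\theta\|^2=\langle\Phi,\theta\rangle$ is the volume of $H^{-1}(0)$ in $B(F)\backslash G(\mathbb A)$. The same computation on the linear group, where $\theta$ is replaced by the constant $1$, involves the same $\kappa$ and the same volume. Hence $\|\theta\|=\|1\|$.

Let $m_j$ be the mean of $|\theta|^2$ over $H^{-1}(j\alpha^\vee)\subset B(F)\backslash G(\mathbb A)$. Then $m_j=\int|\theta|^2E_j\big/\int E_j$, where $E_j(g)$ is the number of line subbundles of degree $-j$ of the rank two bundle defined by $g$.

The pole of the linear Eisenstein series shows that $q^{-2j}E_j$ tends pointwise to a positive constant. Also $E_j\le h_Fq^{2j+2}$ for $j\ge0$. Indeed, if there is one such subbundle, then the maps from a given line bundle of degree $-j$ form a space of dimension at most $2j+2$. By dominated convergence, $m_j\to1$.

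Now compute $m_j$ by Parseval's identity. The constant term contributes $O(q^{-4j/3})$. The rest is
$$h_F^{-1}\sum_{a}\sum_{\omega\neq0}|\mathcal W_\omega(\theta,\overline h_\alpha(a))|^2,$$
where $a$ runs over representatives of the divisor classes of degree $j$. The divisors $\mathfrak D$ that occur have degree $2j+2g_F-2$, and their classes fill one coset of $2\operatorname{Pic}^0$. Each occurs $(q-1)|\operatorname{Pic}^0[2]|$ times.

We detect the coset by the quadratic characters $\chi$ of $\operatorname{Pic}^0$, extended trivially on a fixed class of degree one. We have
$$\sum_{\mathfrak D}\chi(\mathfrak D)\prod_v|b_v(\operatorname{ord}_v\mathfrak D)|^2\,u^{\deg\mathfrak D}=\frac{L(u/q,\chi)\,L(u^3/q^2,\chi)}{Z(u^2/q^2)} .$$
For $\chi\ne1$ this is holomorphic on $|u|\le1$. For $\chi=1$ its only pole there is at $u=1$, and its coefficients tend to $h_Fq^{1-g_F}/(q-1)$. Therefore $m_j\to|c_F|^2q^{1-g_F}$. ∎

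**Lemma 5.2.** *The number $1/c_F$ is integral over $\mathbf Z[1/p]$.*

*Proof.* Take $t_1\in\overline T(\mathbb A)$ with $H(t_1)=\alpha^\vee$. By (2.1), conjugation by a suitable element of $T(\mathbf F_q)\subset G(F)\cap K$ multiplies $t_1$ by a nontrivial cube root of unity. So $\theta$ vanishes on $G(F)t_1K$.

We saw that $E_j(t_1)>0$ for all large $j$. Hence this double coset contains an element $ut$ with $u\in U(\mathbb A)$ and $H(t)\in3Y$. The Fourier expansion at $ut$ reads
$$0=\mathcal W_0(\theta,t)+\sum_{\omega\ne0}\mathcal W_\omega(\theta,t)\,\psi_\omega(u).$$
The first term is a root of unity times a power of $q$. The sum is finite, and by (5.1) it is $c_F$ times a number integral over $\mathbf Z[1/p]$. ∎

*Proof of Theorem D.* Write $w=\mathcal W_\omega(\theta,t)$. By its construction, $\theta$ takes values in $\mathbf Q(\mu_3)$. So an automorphism of $\mathbf Q(\mu_{3p})$ over $\mathbf Q(\mu_3)$ sends $w$ to $\mathcal W_{b\omega}(\theta,t)$ for some $b\in\mathbf F_p^\times$.

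We can write $b=\kappa^2$ with $\kappa\in\mathbf F_q^\times$. The order of $\kappa$ divides $2(p-1)$, so it is prime to $3$, and $\overline h_\alpha(\kappa)$ commutes with $t$. Thus
$$\mathcal W_{b\omega}(\theta,t)=\mathcal W_\omega(\theta,\overline h_\alpha(\kappa)t)=w .$$
This shows that $w\in\mathbf Q(\mu_3)$.

By (5.1) and the two lemmas, $1/w$ lies in $\mathbf Z[\mu_3,1/p]$ and $|w|^2=q^{g_F-1-2\deg D'}$. Since $p$ is inert in $\mathbf Q(\mu_3)$, it follows that
$$w=\pm\,\zeta\sqrt q^{\,g_F-1}q^{-\deg D'},\qquad\zeta^3=1 .$$
Every $\dim V_{\lambda_v}$ is congruent to $1$ modulo $3$, so (1.2) gives $w\equiv\big(\frac{-h_F}3\big)$. This fixes the sign. ∎

## 6. Discussions and future work

The restrictions in our theorems come from the method, and each leaves a problem open.

If $\ell\mid h_F$, then $P(e^{\alpha^\vee})$ is nilpotent in $\mathcal A$, and the argument of §3.2 gives no information. If $n$ is not a prime power, reduction modulo one prime lowers the degree of the cover but does not reach the linear group.

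**Problem [1].** Prove Theorem A for all function fields and all degrees.

The Legendre symbol in (1.2) resembles the character of the Weil representation, evaluated at the action of Frobenius on the $\ell$-torsion of the Jacobian. This suggests a formula valid also when $\ell\mid h_F$. We have not proved one.

**Problem [2].** Lift (1.2) to an equality for every group and in every characteristic.

Over a number field the normalized Whittaker coefficient is not a polynomial, and our argument does not apply. Theorem D shows, however, that over function fields the global constant depends on more than the genus and the field of constants.

**Problem [3].** For a number field containing $\mu_3$, decide whether the sign of the constant of the cubic theta function is governed by the class number and the units modulo $3$.
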